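\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\title[Optimal regularity for semilinear hyperbolic systems]{The optimal Sobolev exponent for semilinear symmetric hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
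We determine the optimal Sobolev exponent for local well-posedness of semilinear symmetric hyperbolic systems with constant coefficients, in every dimension $n$ and for every degree $p$. Nothing is assumed about the multiplicities or the curvature of the characteristic variety. The exponent is $\max\{\frac n2-\frac1{p-1},\frac{n-\beta}2\}$, where $\beta$ measures how much of the variety can lie near one of its tangent hyperplanes. For the wave equation the second number corresponds to Lindblad's exponent. For all other systems we also show that $1+2/\beta$ is the critical power for global stability of the zero solution in Sobolev spaces. The main tool is a scale-invariant estimate for one wave against the energy density of another. As an application, we show that conical refraction raises the exponent for quadratic systems in three dimensions from $1$ to $5/4$.
\end{abstract}

\maketitle

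\section{Introduction}

We study the regularity needed to solve the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
Lu:=\pa_tu+\sum_{i=1}^nA_i\pa_{x_i}u=F(u),\\
u(0)=f\in H^s(\R^n;\C^N).
\end{cases}
\end{equation}
Here the $A_i$ are constant Hermitian matrices, and $F$ is a homogeneous polynomial of degree $p\ge2$ in $u$ and $\bar u$. We write $A(\xi)=\sum\xi_iA_i$ and $S(t)=e^{-itA(D)}$. We assume that $A(\xi)$ is not a multiple of the identity for any $\xi\ne0$. Otherwise one space variable is only a parameter after a linear change of coordinates. Given $L$ and $p$, we ask for which $s$ the problem is well-posed for all $F$.

\begin{definition}\label{def1}
The problem \eqref{eq} is \emph{locally well-posed} (LWP) in $H^s$ if each $f\in H^s$ has a solution $u\in C([0,T);H^s)$ for some $T>0$, which is unique in an auxiliary Banach space, depends continuously on $f$, and keeps any higher Sobolev regularity of $f$.

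It is \emph{ill-posed} in $H^s$ if for every $\ep>0$ there is $f\in C_0^\infty$ with $\|f\|_{H^s}\le\ep$ whose smooth solution either blows up before time $\ep$, or satisfies $\|u(t)\|_{H^s}>1/\ep$ for some $t<\ep$.
\end{definition}

The energy method gives LWP for $s>n/2$, and scaling singles out the exponent
\[
s_c=\frac n2-\frac1{p-1}.
\]
What happens in between has been studied in depth for the wave equation. If $A(\xi)^2=|\xi|^2I$, the substitution $u=(\pa_t-\sum A_i\pa_{x_i})\phi$ turns \eqref{eq} into a system of the form $\Box\phi=(\pa\phi)^p$. In terms of $u$, which has one derivative less than $\phi$, the optimal exponent for such equations is $\max\{s_c,\frac{n+1}4\}$. For the positive results see Ponce and Sideris \cite{PS}, Tataru \cite{Ta}, Zhou \cite{Zh}, and Fang and Wang \cite{FW}. The second obstruction was discovered by Lindblad \cite{L1,L2} for $n=3$, $p=2$. Liu and Wang \cite{LW} proved ill-posedness at the exponent $\frac{n+1}{4}$ itself whenever it is at least $s_c$, and their paper is our starting point.

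Lindblad's exponent comes from the Lorentz group, which a general system does not have. Its characteristic variety may have many sheets, degenerate curvature and singular points, as in elasticity and crystal optics. Dispersive and Strichartz estimates are known for various classes of such operators; see Sugimoto \cite{Su}, Ruzhansky and Smith \cite{RS}, Liess \cite{Li}, and Schippa and Schnaubelt \cite{SS}. They give sufficient conditions on $s$. As far as we know, the optimal exponent for a general system has not been identified.

Let $\tau_1(\xi)\le\dots\le\tau_N(\xi)$ be the eigenvalues of $A(\xi)$. They are analytic on the open dense cone $U$ where the number of distinct eigenvalues is maximal. The set of \emph{group velocities} is the compact set
\[
\cG=\overline{\{\nabla\tau_k(\zeta):\ \zeta\in U,\ 1\le k\le N\}}.
\]
For $v\in\R^n$ put
\[
\Sigma_{j,v}(\ep)=\{\xi\in\R^n:\ |\xi|\le1,\ |\tau_j(\xi)-v\cdot\xi|\le\ep\}.
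\]

\begin{definition}
The \emph{ray exponent} $\beta$ of $L$ is the supremum of all $b\ge0$ for which
\[
|\Sigma_{j,v}(\ep)|\le C_b\,\ep^b\qquad\text{for all }\ep>0,\ v\in\cG,\ 1\le j\le N.
\]
We say that $\beta$ is \emph{attained} if there are $j$, $v\in\cG$ and $c>0$ such that $|\Sigma_{j,v}(\ep)|\ge c\ep^\beta$ for $0<\ep<1$.
\end{definition}

We set
\[
s_r=\frac{n-\beta}2,\qquad s_*=\max\{s_c,s_r\},\qquad q_*=\max\Big\{2,\frac2\beta\Big\},
\]
with $2/\beta=\infty$ if $\beta=0$. Let $\cP$ be the finite-dimensional space of those $F$ of degree $p$ which do not involve $\bar u$.

\begin{theorem}\label{T1}
Let $n\ge1$ and $p\ge2$.
\begin{enumerate}
\item For every $F$, the problem \eqref{eq} is LWP in $H^s$ for all $s>s_*$. If $p>1+q_*$, it is also LWP for $s=s_*$.
\item There is a proper linear subspace $\cN\subset\cP$ such that, for every $F\in\cP\setminus\cN$, the problem \eqref{eq} is ill-posed in $H^s$ for all $s<s_*$. If $\beta$ is attained, it is also ill-posed for $s=s_r$.
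\end{enumerate}
\end{theorem}

\begin{remark}\label{R1}
If $v=\nabla\tau_j(\zeta)$ with $\zeta\in U$, then $\tau_j(\xi)-v\cdot\xi$ vanishes to second order on the ray through $\zeta$. Hence $0\le\beta\le\frac{n-1}2$. For the wave equation $\beta=\frac{n-1}2$, so that $s_r=\frac{n+1}4$. Thus no system has a lower exponent than the wave equation. We shall see in Lemma \ref{rigid} that every other system has $\beta\le1$.
\end{remark}

\begin{remark}
If $\beta\le1$ and $\beta$ is attained, Theorem \ref{T1} decides every value of $s$, including the endpoint. This covers all systems in two dimensions; see Section \ref{S6}. In the remaining cases it may leave $s=s_*$ undecided. The space $\cN$ is where null forms must lie, and we make no claim of optimality for $F\in\cN$.
\end{remark}

The negative part of Theorem \ref{T1} uses complex-valued solutions. For real ones we obtain nonexistence, without any assumption of uniqueness or finite speed of propagation, by using two copies of $L$. This does not change $\beta$. Since $\cP$ is spanned by real polynomials, generic real $F$ lie outside $\cN$.

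\begin{corollary}\label{C1}
Let the $A_i$ be real, and let $F\in\cP\setminus\cN$ have real coefficients. Let $s\ge\frac n2-\frac np$ be as in Theorem \ref{T1}(2). Then for all $f$ outside a meagre subset of $H^s(\R^n;\R^N)$, the problem
\[
Lu=0,\qquad Lw=F(u),\qquad (u,w)(0)=(f,0)
\]
has no solution in $C([0,T];H^s)$ for any $T>0$.
\end{corollary}

The ray exponent also governs small solutions for large times.

\begin{theorem}\label{T2}
\begin{enumerate}
\item Let $p>1+q_*$ and $s\ge s_c$. For every $F$ there is $\delta>0$ such that each $f\in H^s$ with $\|f\|_{H^{s_c}}\le\delta$ has a global solution. It satisfies $\|u(t)\|_{H^s}\le C\|f\|_{H^s}$, and $S(-t)u(t)$ converges in $H^s$ as $t\to\infty$.
\item Let $p<1+2/\beta$. For all $F$ outside a proper linear subspace of $\cP$, all $s$ and all $\ep>0$, there is $f\in C_0^\infty$ with $\|f\|_{H^s}\le\ep$ whose solution either blows up in finite time or has $H^s$ norm larger than $1/\ep$ at some time.
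\end{enumerate}
\end{theorem}

The usual route to positive results is a Strichartz estimate in $L^q_tL^\infty_x$. Such an estimate controls a wave along every curve, and so depends on the sets $\Sigma_{j,v}$ for all $v\in\R^n$; compare the stationary set method of \cite{BGZZ}. The necessary conditions for well-posedness which we derive involve only $v\in\cG$. To obtain matching bounds for an arbitrary variety, we replace the supremum in $x$ by an average against the energy density of a second wave.

\begin{theorem}\label{T3}
Let $q_*<q<\infty$. If $\hat f$ is supported in $\{|\xi|\le\la\}$, then for all $g\in L^2$
\begin{equation}\label{main}
\iint_{\R^{1+n}}|S(t)f|^q\,|S(t)g|^2\,dx\,dt\le C\la^{\frac{nq}2-1}\|f\|_{L^2}^q\|g\|_{L^2}^2 .
\end{equation}
The estimate is false for $0<q<2/\beta$.
\end{theorem}

To prove \eqref{main}, we bound the kernel of $S(t)$ by a superposition of slabs, using the classical decomposition into plane waves \cite{Jo}. The part of the second wave which crosses a slab is controlled by the local smoothing estimate of Kenig, Ponce and Vega \cite{KPV}. The part which travels along the slab is small on average over the slabs, and can be absorbed. Integrals of the energy density over hyperplanes were used for related purposes by Planchon and Vega \cite{PV} and by Bennett and Nakamura \cite{BN}. The resulting Lemma \ref{key} is an inequality of Mizohata--Takeuchi type for a special family of weights. For general weights the Mizohata--Takeuchi inequality is false \cite{Ca}.

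Our proofs are independent of the known results for the wave equation except when $p=2$ and $\beta>1$. There the system reduces to the wave equation in dimension $n\ge4$, and we quote \cite{Zh,Ta}.

Finally, we give an application in which the extremal waves are not Knapp packets, as they are for the wave equation. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices and
\begin{equation}\label{ex}
A(\xi)=\xi_1\,\sigma_1\otimes I+\xi_2\,\sigma_2\otimes I+\xi_3\,(\sigma_3\otimes\sigma_1+c\,I\otimes\sigma_3).
\end{equation}
For $c=0$ this is the massless Dirac operator. For $c>0$ a hyperplane touches the characteristic variety along a whole circular cone. This is the geometry of conical refraction in biaxial crystals.

\begin{theorem}\label{T4}
Let $n=3$, $p=2$, and let $A$ be given by \eqref{ex}. If $c=0$, then \eqref{eq} is LWP in $H^s$ for all $F$ if and only if $s>1$. If $c>0$, this holds if and only if $s>5/4$.
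\end{theorem}

The plan is as follows. Section \ref{S2} contains the standard tools. Theorem \ref{T3} is proved in Section \ref{S3}, apart from its last assertion. Section \ref{S4} gives the positive parts of Theorems \ref{T1} and \ref{T2}, and Section \ref{S5} gives all the negative results. In Section \ref{S6} we compute $\beta$ in examples and prove Theorem \ref{T4}.

\section{Preliminary}\label{S2}

We write $X\les Y$ for $X\le CY$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. Inner products are linear in the first argument.

The $\tau_j$ are Lipschitz, semialgebraic and positively homogeneous of degree one. The complement of $U$ is a proper algebraic set. Let $\Pi_j(\xi)$ be the orthogonal projection onto the eigenspace of $\tau_j(\xi)$. On $U$ the multiplicities are locally constant, $\tau_j$ and $\Pi_j$ are analytic, and $\nabla\tau_j(\zeta)\cdot\zeta=\tau_j(\zeta)$. Each component of $S(t)f$ is a sum of at most $N$ scalar \emph{half waves} $e^{-it\tau_j(D)}f_j$ with $|\hat f_j|\le|\hat f|$.

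We need one fact from real algebraic geometry \cite[Chapter 3]{vdD}: if $Z\subset\R^m\times\R$ is semialgebraic, then the number of connected components of $\{r:(y,r)\in Z\}$ is bounded independently of $y$. We refer to it as \emph{uniform finiteness}.

The first lemma is the local smoothing estimate of \cite{KPV}, with a constant that is uniform in the slab.

\begin{lemma}\label{slab}
Let $w=e^{-it\tau_k(D)}g$ with $g\in L^2$. Uniformly in $\omega\in\Sp$ and $c\in\R$,
\[
\iint\langle x\cdot\omega-ct\rangle^{-2}|w|^2\,dx\,dt\les\int\frac{|\hat g(\zeta)|^2}{|c-\nabla\tau_k(\zeta)\cdot\omega|}\,d\zeta .
\]
\end{lemma}

\begin{proof}
We may assume that the right side is finite and that $\hat g$ is bounded with compact support. Write $\zeta=r\omega+\zeta'$ and $x=(y+ct)\omega+x'$ with $\zeta',x'\perp\omega$. The phase of $w$ becomes
\[
yr+x'\cdot\zeta'+t\Phi(r),\qquad \Phi(r)=cr-\tau_k(r\omega+\zeta').
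\]
For fixed $\zeta'$, the set of $r$ with $\zeta\in U$ and $\Phi'(r)\ne0$ is a union of open intervals $J$. Their number is bounded independently of $\omega,c,\zeta'$, by uniform finiteness. On each $J$ we can use $\Phi$ as a variable, so Plancherel's theorem gives
\[
\int_\R\Big|\int_Je^{i(yr+t\Phi(r))}\hat g(\zeta)\,dr\Big|^2dt=2\pi\int_J\frac{|\hat g(\zeta)|^2}{|\Phi'(r)|}\,dr .
\]
Sum over $J$, use Plancherel's theorem in $x'$, and integrate against $\langle y\rangle^{-2}dy$.
\end{proof}

We shall use the space of waves with bounded quadratic variation, as in Koch and Tataru \cite{KT} and Hadac, Herr and Koch \cite{HHK}. Let $I=[0,T)$ with $0<T\le\infty$. For $u:I\to L^2$ put $\tilde u(t)=S(-t)u(t)$. Let $V$ be the Banach space of right-continuous $u$ with
\[
\|u\|_V=\sup_t\|u(t)\|_{L^2}+\sup_{t_0<\dots<t_m}\Big(\sum_{i=1}^m\|\tilde u(t_i)-\tilde u(t_{i-1})\|_{L^2}^2\Big)^{1/2}<\infty .
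\]
A \emph{step wave} is a finite sum $\sum_i1_{I_i}(t)S(t)g_i$ with disjoint intervals $I_i=[a_i,b_i)$. Its norm in $V$ is at most $3(\sum\|g_i\|_{L^2}^2)^{1/2}$. We write $\cI G(t)=\int_0^tS(t-t')G(t')\,dt'$.

\begin{lemma}\label{V}
\begin{enumerate}
\item If $\|u\|_V\le1$, then $u=\sum_{k\ge0}u_k$ in $L^\infty L^2$, where $u_k$ is a step wave with $O(4^k)$ steps, each of $L^2$ norm $O(2^{-k})$. If $u$ has frequencies in a fixed ball, so do the $u_k$.
\item If $G\in L^1_{\rm loc}(I;L^2)$, then
\[
\|\cI G\|_V\les\sup_{\|w\|_V\le1}\int_I\int|G||w|\,dx\,dt .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $k$. Put $t_0=0$ and $t_{i+1}=\inf\{t>t_i:\|\tilde u(t)-\tilde u(t_i)\|_{L^2}>2^{-k}\}$. By right continuity each increment is at least $2^{-k}$, so the process stops after at most $4^k$ steps. Let $u^{(k)}$ be the step wave equal to $S(t)\tilde u(t_i)$ from $t_i$ until the next such time, or until $T$ if there is none. Then $\|u-u^{(k)}\|_{L^\infty L^2}\le2^{-k}$. Take $u_0=u^{(0)}$ and $u_k=u^{(k)}-u^{(k-1)}$.

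(2) For disjoint intervals $I_i$, the $\ell^2L^2$ norm of the sequence $\int_{I_i}S(-t)G\,dt$ is the supremum of $|\iint\langle G,w\rangle|$ over step waves $w$ on these intervals with $\sum\|g_i\|_{L^2}^2\le1$. This bounds both parts of $\|\cI G\|_V$.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S3}

In this section $\beta>0$, and hence $n\ge2$. Fix $0<b<\min\{\beta,1\}$ and one eigenvalue $\tau=\tau_j$. By homogeneity, for every $v\in\R^n$,
\begin{equation}\label{sphere}
|\{\omega\in\Sp:|\tau(\omega)-v\cdot\omega|\le\rho\}|\le n|\Sigma_{j,v}(\rho)| .
\end{equation}
So for $v\in\cG$ and $\rho>0$ the function $h(\omega)=\tau(\omega)-v\cdot\omega$ satisfies
\begin{equation}\label{two}
\int_{|h|\le\rho}d\omega\le C_0\rho^b,\qquad \int_{|h|>\rho}\frac{d\omega}{|h|}\les\rho^{b-1}.
\end{equation}
The second bound follows from the first by dyadic summation, since $b<1$.

\subsection{About the kernel}
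Let $\chi\in C_0^\infty(0,\infty)$ be real, and put
\[
K(t,x)=\frac1{(2\pi)^n}\int e^{i(x\cdot\xi-t\tau(\xi))}\chi(|\xi|)^2d\xi,\qquad
W(t,x)=\int_{\Sp}\frac{d\omega}{\langle x\cdot\omega-t\tau(\omega)\rangle^{2}}.
\]

\begin{lemma}\label{kernel}
We have $|K(t,x)|\les W(t,x)\les\langle t\rangle^{-b/2}$.
\end{lemma}

\begin{proof}
For the first inequality, use polar coordinates and integrate by parts in the radial variable. This requires no smoothness of $\tau$ on the sphere.

For the second, we claim that $|\Sigma_{j,v}(\ep)|\les\ep^{b/2}$ for all $v\in\R^n$. We may take $\ep<1$. If $|v-v'|\le\ep^{1/2}$ for some $v'\in\cG$, then $\Sigma_{j,v}(\ep)\subset\Sigma_{j,v'}(2\ep^{1/2})$, and the claim follows. Otherwise $U$ is covered by the open sets
\[
U_i=\{\xi\in U:|\pa_i\tau(\xi)-v_i|>(\ep/n)^{1/2}\},\qquad 1\le i\le n.
\]
By uniform finiteness, a line parallel to the $i$th axis meets $U_i$ in a bounded number of intervals. In each of them the set where $|\tau(\xi)-v\cdot\xi|\le\ep$ has length $O(\ep^{1/2})$. Fubini's theorem proves the claim.

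Taking $v=x/t$ and using \eqref{sphere}, we get $W\les\sum_{k\ge0}4^{-k}(2^k/|t|)^{b/2}\les|t|^{-b/2}$. Clearly $W$ is also bounded.
\end{proof}

The decay rate in Lemma \ref{kernel} is crude, and we shall use only that it is positive. The sharp information about the sets $E_\alpha=\{W\ge\alpha\}$ is the following.

\subsection{The energy of a wave on the level sets}

\begin{lemma}\label{key}
For all $\alpha>0$ and $g\in L^2$,
\[
\iint_{E_\alpha}|S(t)g|^2\,dx\,dt\les\alpha^{-1/b}\|g\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
It suffices to treat $w=e^{-it\tau_k(D)}g$. Fix $T<\infty$ and let $E=E_\alpha\cap\{|t|\le T\}$. Let $\Lambda$ be the least constant such that $\iint_E|w|^2\le\Lambda\|g\|_{L^2}^2$ for all $g$. Then $\Lambda\le2T$.

Put $h(\omega,\zeta)=\tau(\omega)-\nabla\tau_k(\zeta)\cdot\omega$. For $\rho>0$ to be chosen, let $Q_\omega$ be the Fourier projection onto $\{\zeta\in U:|h(\omega,\zeta)|\le\rho\}$. By the definition of $W$,
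\begin{align*}
\alpha\iint_E|w|^2&\le\int_{\Sp}\iint_E\frac{|w|^2}{\langle x\cdot\omega-t\tau(\omega)\rangle^{2}}\,dx\,dt\,d\omega\\
&\le2\int_{\Sp}\iint_E|Q_\omega w|^2\,dx\,dt\,d\omega
+2\int_{\Sp}\iint\frac{|(1-Q_\omega)w|^2}{\langle x\cdot\omega-t\tau(\omega)\rangle^{2}}\,dx\,dt\,d\omega .
\end{align*}
Now $Q_\omega w$ is the half wave with data $Q_\omega g$. By the definition of $\Lambda$, Plancherel's theorem and \eqref{two}, the first term is at most
\[
2\Lambda\int_{\Sp}\|Q_\omega g\|_{L^2}^2\,d\omega\le2C_0\rho^b\Lambda\|g\|_{L^2}^2 .
\]
By Lemma \ref{slab} and \eqref{two}, the second term is at most
\[
C\int|\hat g(\zeta)|^2\int_{|h|>\rho}\frac{d\omega}{|h(\omega,\zeta)|}\,d\zeta\le C_1\rho^{b-1}\|g\|_{L^2}^2 .
\]
In both places \eqref{two} was used with $v=\nabla\tau_k(\zeta)\in\cG$. Taking the supremum over $g$, we obtain
\[
\alpha\Lambda\le2C_0\rho^b\Lambda+C_1\rho^{b-1}.
\]
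Choose $\rho$ so that $4C_0\rho^b=\alpha$. Since $\Lambda$ is finite, it follows that $\Lambda\les\rho^{-1}\les\alpha^{-1/b}$. Finally let $T\to\infty$.
\end{proof}

\subsection{Proof of the estimate}
We prove \eqref{main} in the stronger form needed for the nonlinear problem.

\begin{lemma}\label{strich}
Let $q_*<q<\infty$, and let $d\nu=|w|^2dx\,dt$ on $I\times\R^n$, where $\|w\|_V\le1$. If $u\in V$ has frequencies in $\{|\xi|\le\la\}$, then
\begin{equation}\label{Vest}
\|u\|_{L^q(\nu)}\les\la^{\frac n2-\frac1q}\|u\|_V ,
\end{equation}
with a constant independent of $T$ and $w$.
\end{lemma}

\begin{proof}
Choose $b<\min\{\beta,1\}$ with $q>2/b$. Write $w=\sum w_k$ as in Lemma \ref{V}, and let $z_0\in\R^{1+n}$. Lemma \ref{key} holds for translates of $E_\alpha$, because translates of free waves are free waves. Apply it to each step of $w_k$. By Lemma \ref{kernel}, we also know that $z_0+E_\alpha$ lies in a time interval of length $O(\alpha^{-2/b})$. These two facts give
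\[
\iint_{z_0+E_\alpha}|w_k|^2\les\min\{\alpha^{-1/b},\,4^{-k}\alpha^{-2/b}\}.
\]
Summing the square roots over $k$, we get $\nu(z_0+E_\alpha)\les\alpha^{-1/b}\log^2(2+1/\alpha)$. Since $W$ is bounded and $q/2>1/b$,
\begin{equation}\label{schur}
\sup_{z_0}\int W(z-z_0)^{q/2}\,d\nu(z)\les\int_0^{\sup W}\alpha^{\frac q2-1-\frac1b}\log^2(2+1/\alpha)\,d\alpha<\infty .
\end{equation}

Consider $Rf=e^{-it\tau(D)}\chi(|D|)f$ as a map from $L^2(\R^n)$ to $L^q(\nu)$. The operator $RR^*$ has kernel $K(z-z')$ with respect to $\nu$. Since $W$ is even, Lemma \ref{kernel} and \eqref{schur} bound this kernel in $L^{q/2}(\nu)$ in each variable, uniformly in the other. By Young's inequality for integral operators, $RR^*$ maps $L^{q'}(\nu)$ to $L^q(\nu)$. So $R$ is bounded, uniformly in $w$ and $T$.

Rescale, and sum over dyadic frequencies up to $\la$, using $\frac n2-\frac1q>0$. Summing also over the half waves, we obtain \eqref{Vest} for $u=S(t)f$.

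For general $u$ with $\|u\|_V\le1$, write $u=\sum u_k$ as in Lemma \ref{V}. Adding the $q$th powers over the steps gives
\[
\|u_k\|_{L^q(\nu)}\les\la^{\frac n2-\frac1q}\,4^{k/q}\,2^{-k}.
\]
This is summable because $q>2$.
\end{proof}

Taking $T=\infty$ and translating in time, we obtain \eqref{main}. Note that \eqref{Vest} also holds for $q=\infty$, whatever the value of $\beta$, by Bernstein's inequality.

\section{Proof of well-posedness}\label{S4}

\subsection{The multilinear estimate}
From now on $\la,\la_i,\mu\in\{1,2,4,\dots\}$. Let $P_1$ be the Fourier projection onto $\{|\xi|\le1\}$, and for $\la\ge2$ let $P_\la$ be the projection onto $\{\la/2<|\xi|\le\la\}$. Let $Y^s$ be the Banach space of $u\in C(I;H^s)$ with
\[
\|u\|_{Y^s}^2=\sum_\la\la^{2s}\|P_\la u\|_V^2<\infty .
\]
Then $\|u\|_{L^\infty H^s}\les\|u\|_{Y^s}$ and $\|S(t)f\|_{Y^s}\les\|f\|_{H^s}$.

Write $F(u)=\mathbf F(u,\dots,u)$ with $\mathbf F$ symmetric and $\R$-multilinear. We have $s_*>0$ and $s_*\ge\frac n2-\frac np$. So for $s\ge s_*$ and $u_i\in Y^s$, the function $\mathbf F(u_1,\dots,u_p)$ belongs to $C(I;L^1)$, and its dyadic expansion converges there.

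\begin{lemma}\label{dyad}
Let each of $q_2,\dots,q_p$ be larger than $q_*$ or equal to $\infty$, and suppose that $\kappa=1-\sum_{i\ge2}1/q_i\ge0$. If $u_i=P_{\la_i}u_i\in V$, then
\[
\|\cI\mathbf F(u_1,\dots,u_p)\|_V\les T^\kappa\,\|u_1\|_V\prod_{i=2}^p\la_i^{\frac n2-\frac1{q_i}}\|u_i\|_V .
\]
If $\kappa=0$, we allow $T=\infty$ and read $T^\kappa$ as $1$.
\end{lemma}

\begin{proof}
Normalize $\|u_1\|_V=1$ and let $\|w\|_V\le1$. The measure $d\nu=(|u_1|^2+|w|^2)\,dx\,dt$ has mass at most $2T$. By H\"older's inequality,
\[
\iint|\mathbf F(u_1,\dots,u_p)||w|\les\int\prod_{i\ge2}|u_i|\,d\nu\les T^\kappa\prod_{i\ge2}\|u_i\|_{L^{q_i}(\nu)} .
\]
Now use \eqref{Vest} and Lemma \ref{V}(2).
\end{proof}

\begin{lemma}\label{multi}
For $\sigma\ge s$, the estimate
\begin{equation}\label{tame}
\|\cI\mathbf F(u_1,\dots,u_p)\|_{Y^\sigma}\les\Theta\sum_{k=1}^p\|u_k\|_{Y^\sigma}\prod_{i\ne k}\|u_i\|_{Y^s}
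\end{equation}
holds in each of the following cases, where $\kappa>0$ is a constant.
\begin{enumerate}
\item[(a)] $s>s_*$, either $\beta\le1$ or $p\ge3$, and $\Theta=T^\kappa$.
\item[(b)] $s=s_c$, $p>1+q_*$, and $\Theta=1$.
\item[(c)] $s=s_c$, $p>1+q_*$, one of the $u_i$ has frequencies in $\{|\xi|\le\la\}$, and $\Theta=(T\la)^\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand each $u_i$ dyadically. By symmetry it suffices to sum the terms with $\la_1\ge\dots\ge\la_p$. Such a term is annihilated by $P_\mu$ unless $\mu\le2p\la_1$. Since $\sigma>0$, the matrix $(\mu/\la_1)^\sigma1_{\mu\le2p\la_1}$ is bounded on $\ell^2$. By Lemma \ref{dyad}, the sum therefore has $Y^\sigma$ norm at most
\[
C\,T^\kappa\,\|u_1\|_{Y^\sigma}\,\mathcal S,\qquad
\mathcal S=\sum_{\la_2\ge\dots\ge\la_p}\ \prod_{i=2}^p\la_i^{\frac n2-\frac1{q_i}}\|P_{\la_i}u_i\|_V .
\]

(a) Here $s_*=\frac n2-1/\max\{p-1,q_*\}$. Take all $q_i$ equal to a number $q>\max\{p-1,q_*\}$ with $\frac n2-\frac1q<s$, or take $q=\infty$ if $\beta=0$. Then $\kappa>0$, and $\mathcal S\les\prod_{i\ge2}\|u_i\|_{Y^s}$ by geometric summation.

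(b) Here $p\ge4$. Take
\[
\frac1{q_2}=\frac1{p-1}+(p-2)\eta,\qquad\frac1{q_i}=\frac1{p-1}-\eta\quad(i\ge3),
\]
with $\eta>0$ so small that $q_*<q_i<\infty$ for all $i$. The reciprocals add up to $1$. With $c_{i,\mu}=\mu^{s_c}\|P_\mu u_i\|_V$, we have
\[
\mathcal S=\sum_{\la_2\ge\dots\ge\la_p}c_{2,\la_2}\prod_{i=3}^p\Big(\frac{\la_i}{\la_2}\Big)^\eta c_{i,\la_i}\les\prod_{i\ge2}\|u_i\|_{Y^{s_c}} .
\]
In the last step we summed over $\la_4,\dots,\la_p$ first, and then used Schur's test in $\la_2,\la_3$.

(c) Now only terms with $\la_p\le\la$ occur. Replacing $q_p$ by $\infty$ in the proof of (b) multiplies the bound for each term by $(T\la_p)^{1/q_p}\le(T\la)^{1/q_p}$.
\end{proof}

\subsection{Local and global solutions}
We solve $u=S(t)f+\cI F(u)$ by contraction.

In case (a), estimate \eqref{tame} with $\sigma=s$ gives a solution in $Y^s$, with $T$ depending only on $\|f\|_{H^s}$. It also gives uniqueness in $Y^s$ and Lipschitz dependence on $f$. If $f\in H^\sigma$, then \eqref{tame} shows that the iterates are bounded in $Y^\sigma$ for a time depending only on $\sigma$ and $\|f\|_{H^s}$. Repeating this gives persistence of regularity.

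Next let $p>1+q_*$, so that $s_*=s_c$. By (b) with $T=\infty$, if $\delta$ is small, the iteration preserves the set
\[
\{u:\ \|u\|_{Y^{s_c}}\le C\delta,\ \|u\|_{Y^s}\le C\|f\|_{H^s}\}
\]
and contracts in $Y^{s_c}$. Each $P_\la\tilde u$ has finite quadratic variation, and hence has a limit as $t\to\infty$. Since $u\in Y^s$, it follows that $\tilde u$ converges in $H^s$. This proves Theorem \ref{T2}(1).

For large $f\in H^{s_c}$, split $f=f'+f''$, where $f'$ has frequencies in $\{|\xi|\le\la\}$ and $\|f''\|_{H^{s_c}}\le\delta$. Iterate in the ball of radius $C\delta$ about $S(t)f'$ in $Y^{s_c}$. Terms containing $S(t)f'$ are small for small $T$ by (c), and the remaining term is small by (b). So we again have a contraction, uniformly for data near $f$.

Any element of $Y^{s_c}$ can be split in the same way into a part of bounded frequency and a small part. Then (b) and (c) give uniqueness in $Y^{s_c}$. They also bound the $Y^\sigma$ norm of a more regular solution by $C\|u(t_0)\|_{H^\sigma}$ on subintervals $[t_0,t_1)$ of fixed length, which gives persistence of regularity.

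This proves Theorem \ref{T1}(1), except when $p=2$ and $\beta>1$.

\subsection{The case of the wave equation}

\begin{lemma}\label{rigid}
If $\beta>1$, then $n\ge4$, and after a change of variables $x\mapsto M(x-tv_0)$ with $M$ invertible we have $A(\xi)^2=|\xi|^2I$. In particular $\beta=\frac{n-1}2$.
\end{lemma}

\begin{proof}
We have $n\ge4$ by Remark \ref{R1}. No $\tau_j$ is linear, since otherwise $\beta=0$.

Let $v\in\cG$ and $h(\xi)=\tau_j(\xi)-v\cdot\xi$. Suppose that $h$ changes sign. Then there are balls $B$ and $B+\xi_0$ inside the unit ball on which $h>0$ and $h<0$, respectively. Each segment $[\xi,\xi+\xi_0]$ with $\xi\in B$ contains a zero of $h$. As $h$ is Lipschitz, it meets $\Sigma_{j,v}(\ep)$ in length at least $c\ep$ for small $\ep$. By Fubini's theorem $|\Sigma_{j,v}(\ep)|\ge c'\ep$, contrary to $\beta>1$.

So for each $v\in\cG$, either $\tau_j(\xi)\ge v\cdot\xi$ for all $\xi$, or $\tau_j(\xi)\le v\cdot\xi$ for all $\xi$. For fixed $j$ the same alternative holds for all $v$, since $v\cdot\xi\le\tau_j(\xi)\le v'\cdot\xi$ would force $v=v'$ and make $\tau_j$ linear. In the first alternative,
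\[
\tau_j(\zeta)\ge\nabla\tau_N(\zeta)\cdot\zeta=\tau_N(\zeta)\qquad(\zeta\in U),
\]
so $\tau_j\equiv\tau_N$. In the second, $\tau_j\equiv\tau_1$.

Since $\tau_j(-\xi)=-\tau_{N+1-j}(\xi)$, each alternative occurs for half of the indices. Hence $\frac12(\tau_1+\tau_N)=\frac1N\operatorname{tr}A$ is a linear function $v_0\cdot\xi$, and $(A(\xi)-v_0\cdot\xi)^2$ is a quadratic form times the identity. By our standing assumption on $A$, this form is positive definite. It remains to note that the stated changes of variables preserve $\beta$.
\end{proof}

Let now $p=2$, $n\ge4$ and $A(\xi)^2=|\xi|^2I$. With $\tilde L=\pa_t-\sum A_i\pa_{x_i}$ we have $L\tilde L=\Box$. So $u=\tilde L\phi$ solves \eqref{eq} if
\[
\Box\phi=F(\tilde L\phi),\qquad\phi(0)=0,\quad\pa_t\phi(0)=f .
\]
Zhou \cite{Zh} for $n=4$ and Tataru \cite{Ta} for $n\ge5$ proved that wave equations whose nonlinearity is quadratic in $\pa\phi$ are LWP in $H^\sigma\times H^{\sigma-1}$ for $\sigma>\max\{\frac n2,\frac{n+5}4\}$. Their proofs use bilinear estimates with no null structure, and so apply to systems. With $\sigma=s+1$, their condition is exactly $s>s_*$. This completes the proof of Theorem \ref{T1}(1).

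\section{Proof of ill-posedness}\label{S5}

In this section $F\in\cP$ and $0<T\le\infty$. We write $H^\infty=\bigcap_\sigma H^\sigma$ and
\[
B_F(f)=\cI F(S(\cdot)f).
\]
Testing the first nonlinear iterate goes back to Bourgain \cite{Bo}; see also Bejenaru and Tao \cite{BT}. Since $F$ is holomorphic, a bound on the solutions already forces a bound on this iterate.

\subsection{Reduction to an inequality along rays}

\begin{lemma}\label{cauchy}
Suppose that there are $\delta,M>0$ such that each $f\in C_0^\infty$ with $\|f\|_{H^s}\le\delta$ has a smooth solution on $[0,T)$ with $\|u(t)\|_{H^s}\le M$. Then
\begin{equation}\label{iter}
\|B_F(f)(t)\|_{H^s}\le C\|f\|_{H^s}^p\qquad(0\le t<T,\ f\in H^\infty).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\sigma>\max\{s,n/2\}$, $t<T$, and $f\in C_0^\infty$ with $\|f\|_{H^s}=1$. Let $u_z$ be the solution with data $zf$, where $z\in\C$ and $|z|<\delta$. The flow in the algebra $H^\sigma$ is obtained by Picard iteration on short intervals, so it is holomorphic wherever it is defined. Thus $z\mapsto u_z(t)\in H^\sigma$ is holomorphic. Its Taylor coefficient of order $p$ is $B_F(f)(t)$. Cauchy's estimate in $H^s$ gives \eqref{iter} with $C=M\delta^{-p}$. The estimate extends to $H^\infty$ because $B_F$ is continuous on $H^\sigma$.
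\end{proof}

The next condition is analogous to the Takeuchi--Mizohata condition for Schr\"odinger equations \cite{Mi}, and is likewise obtained by geometric optics.

\begin{lemma}\label{probe}
Assume \eqref{iter}. Let $\zeta\in U$, $v=\nabla\tau_k(\zeta)$, and let $e$ be a unit vector with $A(\zeta)e=\tau_k(\zeta)e$. Then for $f\in H^\infty$ and $u=S(\cdot)f$,
\begin{equation}\label{ray}
\Big|\int_0^t\big\langle F'(u(t',t'v))e,e\big\rangle\,dt'\Big|\le C\|f\|_{H^s}^{p-1}\qquad(0\le t<T),
\end{equation}
where $C$ is independent of $k,\zeta,e,t$ and $f$.
\end{lemma}

\begin{proof}
Apply Cauchy's estimate to the polynomial $z\mapsto B_F(f+zg)(t)$ on the circle $|z|=\|f\|_{H^s}/\|g\|_{H^s}$, and pair its derivative at $0$ with $S(t)g$. This gives
\[
\Big|\int_0^t\!\int\langle F'(u)S(t')g,S(t')g\rangle\,dx\,dt'\Big|\les\|f\|_{H^s}^{p-1}\|g\|_{H^s}\|g\|_{H^{-s}} .
\]
Take $g=e^{i\mu x\cdot\zeta}\varphi(x)e$, with $\hat\varphi\in C_0^\infty$ and $\|\varphi\|_{L^2}=1$, and let $\mu\to\infty$. Then $\|g\|_{H^s}\|g\|_{H^{-s}}\to1$. For bounded $\eta$,
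\[
\Pi_k(\mu\zeta+\eta)e=e+O(\mu^{-1}),\qquad\tau_k(\mu\zeta+\eta)=\mu\tau_k(\zeta)+v\cdot\eta+O(\mu^{-1}).
\]
Hence, uniformly for $0\le t'\le t$,
\begin{equation}\label{wkb}
S(t')g=e^{i\mu(x\cdot\zeta-t'\tau_k(\zeta))}\varphi(x-t'v)e+O_{L^2}(\mu^{-1}).
\end{equation}
Since $u$ is bounded, in the limit we obtain
\[
\Big|\int_0^t\!\int\langle F'(u)e,e\rangle|\varphi(x-t'v)|^2\,dx\,dt'\Big|\les\|f\|_{H^s}^{p-1}.
\]
Finally dilate $\varphi$ so that $|\varphi|^2$ tends to the Dirac mass.
\end{proof}

\subsection{About the initial data}

\begin{lemma}\label{data}
Suppose that \eqref{ray} holds for every $F\in\cP$, with $C$ depending on $F$. Then for all $j$, all $v\in\cG$ and all $R>1/T$,
\begin{equation}\label{nec}
\int_{|\tau_j(\xi)-v\cdot\xi|\le R}\langle\xi\rangle^{-2s}\,d\xi\les R^{\frac2{p-1}} .
\end{equation}
\end{lemma}

\begin{proof}
The integral in \eqref{ray} is linear in $F$. Using a basis of $\cP$, we see that $C$ is uniform on bounded subsets of $\cP$. Given $e$ and $1\le l\le N$, put $u^\perp=u-\langle u,e\rangle e$ and
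\[
F(u)=e\int_0^{\langle u,e\rangle}\big((u^\perp+ze)_l\big)^{p-1}\,dz ,
\]
where the subscript denotes the $l$th component. These $F$ form a bounded subset of $\cP$, and $\langle F'(u)e,e\rangle=u_l^{p-1}$. Therefore
\begin{equation}\label{ray2}
\Big|\int_0^tu_l(t',t'v)^{p-1}dt'\Big|\les\|f\|_{H^s}^{p-1}\qquad(0\le t<T).
\end{equation}
By continuity this holds for all $v\in\cG$.

Let $h(\xi)=\tau_j(\xi)-v\cdot\xi$, let $E$ be a bounded measurable subset of $\{|h|\le R\}$, and let $\mathbf e_l$ be the $l$th coordinate vector. Take
\begin{equation}\label{f}
\hat f(\xi)=1_E(\xi)\langle\xi\rangle^{-2s}\Pi_j(\xi)\mathbf e_l .
\end{equation}
With $dm_l=(2\pi)^{-n}\langle\xi\rangle^{-2s}|\Pi_j(\xi)\mathbf e_l|^2d\xi$, we have
\[
\|f\|_{H^s}^2=m_l(E),\qquad u_l(t',t'v)=\int_Ee^{-it'h(\xi)}\,dm_l(\xi).
\]
For $0\le t'\le1/(pR)$, the last integral has argument at most $1/p$ in absolute value, and modulus at least $m_l(E)/2$. So the real part of its $(p-1)$st power is at least $c\,m_l(E)^{p-1}$. Now \eqref{ray2} with $t=1/(pR)$ gives
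\[
R^{-1}m_l(E)^{p-1}\les m_l(E)^{\frac{p-1}2},
\]
that is, $m_l(E)\les R^{2/(p-1)}$. Sum over $l$, use $\sum_l|\Pi_j\mathbf e_l|^2=\operatorname{tr}\Pi_j\ge1$, and let $E$ exhaust $\{|h|\le R\}$.
\end{proof}

\subsection{Proof of Theorems \ref{T1}(2) and \ref{T2}(2)}
Let $\cN_s$ be the set of $F\in\cP$ which satisfy \eqref{ray} for some $C$ and some $T>0$. It is a linear subspace, and it increases with $s$. By Lemmas \ref{cauchy} and \ref{probe}, the problem \eqref{eq} is ill-posed in $H^s$ whenever $F\notin\cN_s$.

Suppose that $\cN_s=\cP$ with $s>0$. One finite $T$ then works for a basis of $\cP$, so \eqref{nec} holds. Restricting the integral to $|\xi|\le r$, where $r\ge1$, we get
\[
r^{n-2s}\,|\Sigma_{j,v}(R/r)|\les R^{\frac2{p-1}}\qquad(v\in\cG,\ R>1/T).
\]
Taking $R$ fixed shows that $\beta\ge n-2s$, that is, $s\ge s_r$. Taking $R=Cr$ with $C$ so large that $\Sigma_{j,v}(C)$ is the unit ball shows that $s\ge s_c$. If $\beta$ is attained at $(j,v)$, then $s=s_r$ is impossible too, since the left side of \eqref{nec} is at least
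\[
c\int_1^\infty r^{n-2s}|\Sigma_{j,v}(R/r)|\,\frac{dr}r=\infty .
\]
By monotonicity, $\cN_s$ is therefore a proper subspace for every $s$ in Theorem \ref{T1}(2). Let $\cN$ be the union of these subspaces. They are nested and $\cP$ has finite dimension, so $\cN$ is a proper subspace. This proves Theorem \ref{T1}(2).

For Theorem \ref{T2}(2), define $\cN_s^\infty$ in the same way with $T=\infty$. If $\cN_s^\infty=\cP$, then \eqref{nec} holds for all $R>0$. It gives $|\Sigma_{j,v}(R)|\les R^{2/(p-1)}$, so $p\ge1+2/\beta$. Hence $\bigcup_s\cN_s^\infty$ is a proper subspace when $p<1+2/\beta$. Lemmas \ref{cauchy} and \ref{probe} with $T=\infty$ finish the proof.

\subsection{Proof of Corollary \ref{C1}}
We have $H^s\subset L^p$ and $L^1\subset H^{-n}$. So $f\mapsto B_F(f)(t)$ is continuous from $H^s$ to $H^{-n}$. By uniqueness for the linear equation, any solution has $w=B_F(f)$. The data which admit a solution thus lie in the union of the closed sets
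\[
Z_k=\big\{f\in H^s(\R^n;\R^N):\ \|B_F(f)(t)\|_{H^s}\le k\ \text{ for }0\le t\le1/k\big\}.
\]
Suppose that some $Z_k$ contains a ball about $f_0$. The identity
\[
p!\,B_F(f)=\sum_{m=0}^p(-1)^{p-m}\binom pm B_F(f_0+mf)
\]
then gives \eqref{iter} for real $f$, and polarization gives it for complex $f$. By Lemma \ref{probe}, $F\in\cN_s\subset\cN$, a contradiction. So each $Z_k$ is nowhere dense.

\subsection{Sharpness of Theorem \ref{T3}}
Suppose that \eqref{main} holds for some $q>0$. Use \eqref{wkb} on bounded time intervals, and let $|\varphi|^2$ concentrate. This gives $\int|u(t,tv)|^qdt\les\|f\|_{L^2}^q$ for $v\in\cG$, whenever $\hat f$ is supported in the unit ball. Take the data \eqref{f} with $s=0$ and $E=\Sigma_{j,v}(\ep)$. Then $\ep^{-1}m_l(E)^q\les m_l(E)^{q/2}$. Summing over $l$ gives $|\Sigma_{j,v}(\ep)|\les\ep^{2/q}$, so $q\ge2/\beta$.

\section{Computation of the ray exponent}\label{S6}

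\subsection{Systems in two dimensions}
Let $n=2$. By Rellich's theorem, the eigenvalues of the Hermitian families $A(1,y)$ and $A(y,1)$ can be labelled as real analytic functions $a_i(y)$ near $[-1,1]$. If one of them is affine, then $\beta=0$, and $\beta$ is attained. Otherwise let $k\ge2$ be the largest order of vanishing at $y_0$ of
\[
a_i(y)-a_i(y_0)-a_i'(y_0)(y-y_0),
\]
over all $i$ and all $y_0\in[-1,1]$. It is finite, since each $a_i''$ has finitely many zeros there.

\begin{lemma}\label{2d}
We have $|\Sigma_{j,v}(\ep)|\les\ep^{1/k}$ uniformly in $v\in\R^2$. Moreover $\beta=1/k$, and $\beta$ is attained.
\end{lemma}

\begin{proof}
We can cover $[-1,1]$ by finitely many intervals, on each of which some $|a_i^{(m)}|$ with $2\le m\le k$ is bounded below. Van der Corput's sublevel set estimate gives $|\{y\in[-1,1]:|a_i(y)-\ell(y)|\le\ep\}|\les\ep^{1/k}$, uniformly in the affine function $\ell$. The first assertion follows by integrating in $r$ over the sectors $\xi=\pm r(1,y)$ and $\xi=\pm r(y,1)$.

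For the lower bound, take $\ell$ to be the tangent line at a point of order $k$. The corresponding $v$ is a limit of gradients $\nabla\tau_j(\zeta)$ with $\zeta\in U$, so it belongs to $\cG$.
\end{proof}

Thus in two dimensions \eqref{eq} is LWP for all $F$ exactly when $s>1-\frac1{2k}$ if $p\le2k+1$, and exactly when $s\ge1-\frac1{p-1}$ if $p>2k+1$.

\subsection{Proof of Theorem \ref{T4}}
Put $\xi'=(\xi_1,\xi_2)$ and
\[
H=(\xi_1\sigma_1+\xi_2\sigma_2)\otimes I+c\,\xi_3\,I\otimes\sigma_3 .
\]
This matrix has eigenvalues $\pm|\xi'|\pm c\xi_3$, and it anticommutes with $\sigma_3\otimes\sigma_1$. Hence the eigenvalues of \eqref{ex} are
\[
\pm\sqrt{\xi_3^2+(|\xi'|\pm c\xi_3)^2}.
\]
If $c=0$, they are $\pm|\xi|$. Then $\beta=1$, and $\beta$ is attained.

Let $c>0$. On each half plane bounded by the $\xi_3$ axis, the eigenvalues are, up to sign, square roots of two fixed positive definite quadratic forms in $(|\xi'|,\xi_3)$. The proof of Lemma \ref{2d} with $k=2$ shows that $\Sigma_{j,v}(\ep)$ meets each half plane in area $O(\ep^{1/2})$, uniformly in $v$. Integrating in the angle gives $\beta\ge1/2$.

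On the other hand, the eigenvalue $\tau=\sqrt{\xi_3^2+(|\xi'|-c\xi_3)^2}$ is simple on the cone $|\xi'|=c\xi_3>0$, and has gradient $v=(0,0,1)$ there. So $v\in\cG$. For $\xi_3>0$ we have
\[
0\le\tau(\xi)-v\cdot\xi\le\frac{(|\xi'|-c\xi_3)^2}{2\xi_3}.
\]
The corresponding sublevel set therefore has measure at least $c'\ep^{1/2}$. Hence $\beta=1/2$, and $\beta$ is attained.

Since $s_c=1/2$, we get $s_*=s_r=1$ for $c=0$, and $s_*=s_r=5/4$ for $c>0$. Theorem \ref{T4} now follows from Theorem \ref{T1}. By Theorem \ref{T2}, the same perturbation raises the critical power for global stability from $3$ to $5$.

\end{document}
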